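\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thr}{Theorem}[section]
\newtheorem{prp}[thr]{Proposition}
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{crl}[thr]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thr]{Definition}
\newtheorem{rmr}[thr]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fS}{\mathfrak S}
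\newcommand{\fU}{\mathfrak U}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cone}[1]{\langle #1\rangle}

\begin{document}

\title[A toric threefold without stability conditions]
{A smooth complete toric threefold without stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derived category of a smooth projective complex variety always has
a Bridgeland stability condition. We show that projectivity cannot be
replaced by completeness. We give an explicit smooth complete toric
threefold with no stability conditions, and deduce that such varieties
exist in every dimension at least three. The obstruction is a Tate
curve lying in a formal deformation of the variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The aim of this paper is to construct a smooth complete complex variety
whose bounded derived category of coherent sheaves has no stability
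conditions. Our example is a toric threefold $Y$ given by a fan with
$14$ rays (see Section~\ref{fan}). We prove that
\emph{every noetherian heart of a bounded t-structure on $D^b(\coh Y)$
contains a nonzero object whose class in $K(Y)\otimes\Q$ is zero}.
The same holds for $Y\times\PP^n$. It follows that \emph{in every
dimension at least three there is a smooth complete toric variety with
no stability conditions} (see Theorem~\ref{main}).

Stability conditions on triangulated categories were introduced by
Bridgeland \cite{Bridgeland}. As is now customary, we include the
support property of Kontsevich and Soibelman \cite{KS} in the
definition. Their existence has been a basic problem of the theory
from the start. They were constructed on surfaces in
\cite{BridgelandK3,AB}, and a conjectural construction on projective
threefolds was given in \cite{BMT}. Recently Li \cite{Li} proved that
they exist on all smooth projective complex varieties. These
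constructions start from an ample class, although the definition does
not mention one. This leaves the question whether stability conditions
exist on all smooth complete varieties. Smooth complete curves and
surfaces are projective, so our result answers the question in all the
remaining dimensions.

The usual witness of non-projectivity, a numerically trivial effective
curve, does not obstruct stability conditions. For example, suppose
that a smooth projective threefold contains two disjoint numerically
equivalent $(-1,-1)$-curves. Flopping one of them creates a numerically
trivial effective curve, but does not change the derived category
\cite{BO}. The point is that we may not assume that skyscraper sheaves
are stable, or that the heart is related to the geometry in any way.

Our obstruction appears only after the variety is deformed. The
threefold $Y$ contains a cycle of twelve rational curves, and a
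one-parameter subgroup $\Gm$ of the torus flows around this cycle in
one direction. We will show that $Y$ has a $\Gm$-equivariant formal
deformation in which the cycle is smoothed to a Tate curve. An
equivariant line bundle on the Tate curve can be joined, by a chain of
degenerations, to the same bundle with its linearization multiplied by
a character. On the other hand, a noetherian heart on $Y$ allows us to
cut a sheaf on the deformation into pieces that lie in this heart, and
the equivariant Euler characteristics of the pieces do not change along
the chain. So they are invariant under multiplication by a character,
and this forces the pieces to be numerically trivial.

The main tool is the constant family of t-structures of Abramovich and
Polishchuk \cite{AP}, in the generality established by Polishchuk
\cite{Polishchuk}. The pieces mentioned above are defined by a
Bockstein construction. It takes the place of the semistable reduction
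arguments of \cite{Langton,AP,BLMNPS}, and it needs neither moduli
spaces nor an algebraic total space. The idea that a deformation of a
non-projective variety can lose its algebraicity goes back to the
examples of Campana \cite{Campana} and of LeBrun and Poon \cite{LP}
among twistor spaces. Deformations of smooth complete toric varieties
were studied by Ilten \cite{Ilten} and by Ilten and Turo \cite{IT}, and
we compute the obstruction group by their method.

Section~\ref{prelim} recalls what we need about stability conditions
and constant families of t-structures. In Section~\ref{formal} we
extend a noetherian heart to a formal deformation and define the pieces
of a sheaf. In Section~\ref{tate} we show that a Tate curve produces
numerically trivial objects in every noetherian heart. In
Section~\ref{toric} we construct the threefold $Y$ and its deformation,
and prove the main theorem.

\section{Preliminaries}\label{prelim}
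We work over $\C$. For a scheme $X$ of finite type, we write
$D(X)=D^b(\coh X)$ and denote its Grothendieck group by $K(X)$. All
functors between derived categories are derived. By a \emph{heart} we
mean the heart of a bounded t-structure. The cohomology objects with
respect to the heart under consideration are denoted by $\cH^j$.

\subsection{Stability conditions}
\begin{dfn}\label{dfn:stab}
A stability condition on $D(X)$ consists of a heart $\cA\subset D(X)$
and a homomorphism $Z:K(X)\to\C$, factoring through a surjection
$v:K(X)\to\Lambda$ onto a free abelian group of finite rank, such that
\begin{enumerate}
\item For every nonzero $A\in\cA$ we have
$Z(A)\in\R_{>0}\,e^{\pi i\phi(A)}$ with $0<\phi(A)\le1$.
\item Every object of $\cA$ has a Harder--Narasimhan filtration with
respect to $\phi$.
\item (Support property) For some norm on $\Lambda\otimes\R$ we have
$\|v(A)\|\le|Z(A)|$ for all semistable $A\in\cA$.
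\end{enumerate}
\end{dfn}

Note that the lattice $\Lambda$ is arbitrary. By the first condition,
a nonzero object of $\cA$ has a nonzero class in $K(X)\otimes\Q$.

\begin{lmm}\label{lmm:noeth}
If $D(X)$ has a stability condition, then it has one with a noetherian
heart.
\end{lmm}
\begin{proof}
By Bridgeland's deformation theorem \cite[Theorem~1.2]{Bridgeland} (see
\cite{Bayer} for the version with the support property), the map
$(\cA,Z)\mapsto Z\in\Hom(\Lambda,\C)$ is a local homeomorphism. So we
may assume that $Z(\Lambda)\subset\Q+i\Q$. Then the images of $Z$ and
of its imaginary part are discrete, and $\cA$ is noetherian by
\cite[Prop.~5.0.1]{AP}.
\end{proof}

\subsection{Constant families of t-structures}
Until the end of Section~\ref{tate}, $X$ is a smooth complete variety
and $\cA\subset D(X)$ is a noetherian heart. The corresponding
t-structure extends to the unbounded derived category $D_{qc}(X)$ of
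quasi-coherent sheaves, with $D_{qc}^{\le0}(X)$ generated by the
$\cA[k]$, $k\ge0$, under extensions and direct sums.

\begin{thr}[{\cite[Theorem~3.3.6]{Polishchuk}}]\label{thr:const}
Let $S$ be an affine scheme of finite type and let $p:X\times S\to X$ be
the projection. Then the subcategories
$$\{G\mid p_*G\in D_{qc}^{\le0}(X)\},\qquad
\{G\mid p_*G\in D_{qc}^{\ge0}(X)\}$$
form a bounded t-structure on $D(X\times S)$. Its heart $\cA_S$ is
noetherian. The restriction to $X\times S'$, for an affine open subset
$S'\subset S$, is t-exact.
\end{thr}

\begin{rmr}
No projectivity is assumed in \cite{Polishchuk}, but the t-structure is
required to be bounded with respect to the standard one. This is
automatic for smooth complete $X$. Indeed, the structure sheaf of the
diagonal lies in the thick subcategory generated by some object
$E\boxtimes E'$ (see \cite[Section~3.4]{BvdB}). Hence every coherent
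sheaf $F$ is obtained from $R\Gamma(E\otimes F)\otimes E'$ by one fixed
finite sequence of shifts, cones and direct summands. So there is a
constant $c$ such that $\cH^j(F)=0$ for $|j|>c$ and all sheaves $F$.
The opposite bounds follow by taking orthogonals.
\end{rmr}

The description of $\cA_S$ has two immediate consequences. An
automorphism of $X$ that preserves $\cA$ also preserves $\cA_S$. For a
closed point $t\in S$, the direct image $i_{t*}$ under
$i_t:X\times\{t\}\to X\times S$ is t-exact. We write $G_t=i_t^*G$ for
the derived fibre.

The next two lemmas are versions of results from
\cite[Section~3]{AP} and \cite[Section~3.5]{Polishchuk}. We include
their short proofs.

\begin{lmm}\label{lmm:fibre}
Let $B=\Spec\C[z^{\pm1}]$ and $G\in\cA_B$. Then $G_t\in\cA$ for all but
finitely many $t\in B$. Moreover, either $G_t\ne0$ for all $t$, or $G$
is supported over a finite subset of~$B$.
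\end{lmm}
\begin{proof}
The object $i_{t*}G_t$ is the cone of $z-t:G\to G$. The sum of the
subobjects $\ker(z-t)\subset G$ is direct. As $G$ is noetherian, almost
all of them vanish. For such $t$ we have $i_{t*}G_t\in\cA_B$, and
therefore $G_t\in\cA$. For the second statement, the set of $t$ with
$G_t\ne0$ is the image of the support of $G$. It is closed, since $X$
is complete.
\end{proof}

\begin{lmm}\label{lmm:inv}
If $\Gm$ acts on $X$, then $g^*\cA=\cA$ for all $g\in\Gm(\C)$.
\end{lmm}
\begin{proof}
We identify $\Gm$ with $B$. Let $A\in\cA$ and let $G\in D(X\times B)$
be its pullback under the action map, so that $G_g=g^*A$. The cone of
$z-1$ on $G$ is $i_{1*}A\in\cA_B$. Hence, for $j\ne0$, the endomorphism
$z-1$ of $\cH^j(G)$ is surjective. It is then bijective, as $\cA_B$ is
noetherian. Thus $\cH^j(G)_1=0$, and $\cH^j(G)$ is supported over a
finite set. By Lemma~\ref{lmm:fibre} we get
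$g^*A=\cH^0(G)_g\in\cA$ for almost all $g$.

Now fix any $g$ and put $A'=g^*A$. By what we have proved, there is an
$h$ such that $h^*A'$ and all the objects $h^*\cH^j(A')$ lie in $\cA$.
Then $h^*\cH^j(A')=\cH^j(h^*A')=0$ for $j\ne0$, so $A'\in\cA$.
\end{proof}

\section{Hearts on formal deformations}\label{formal}
All formal schemes below are $s$-adic formal schemes over $\C[[s]]$, and
their products are taken over $\C[[s]]$. A hat denotes the $s$-adic
completion. Let $\fX$ be a formal deformation of $X$, that is, a smooth
formal scheme with special fibre $X$. We put
$$\fU=\Spf\C[u,v]^\wedge,\qquad s=uv.$$
Let $\fS\subset\fU$ be an affine open subset, let $S$ be its special
fibre, and let
$$i:X\times S\to\fX\times\fS$$
be the inclusion. It is the zero locus of the nonzerodivisor $s$. We
denote by $D(\fX\times\fS)$ the derived category of complexes of
$\cO$-modules with bounded coherent cohomology. The formal scheme
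$\fX\times\fS$ is smooth over $\fS$, so it is covered by formal spectra
of regular rings of finite dimension. Therefore all objects of
$D(\fX\times\fS)$ are perfect. This is not true for $D(X\times S)$, as
$S$ may have a node.

For $E\in D(\fX\times\fS)$ and $G\in D(X\times S)$, there are functorial
triangles
\begin{equation}\label{eq:tr1}
E\xrightarrow{\ s\ }E\to i_*i^*E\to E[1],
\end{equation}
\begin{equation}\label{eq:tr2}
G[1]\to i^*i_*G\to G\to G[2].
\end{equation}
The second one is obtained by tensoring $G$ with the complex of
bimodules
$\cO_{X\times S}\otimes^L_{\cO_{\fX\times\fS}}\cO_{X\times S}$, whose
cohomology is $\cO_{X\times S}$ in degrees $-1$ and $0$.

\subsection{Torsion objects}
Let $\cD\subset D(\fX\times\fS)$ be the subcategory generated by
$i_*D(X\times S)$ under shifts and cones. Let $\cB\subset\cD$ be the
extension closure of $i_*\cA_S$. The following argument is the one of
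\cite[Section~1.3]{BBD}.

\begin{prp}\label{prp:heart}
The category $\cB$ is a noetherian heart in $\cD$. The functor $i_*$ is
t-exact and identifies $\cA_S$ with the full subcategory of objects of
$\cB$ killed by $s$.
\end{prp}
\begin{proof}
For $G,G'\in\cA_S$, adjunction and \eqref{eq:tr2} give
$$\Hom(i_*G,i_*G'[k])=\Hom(G,G'[k]),\qquad k\le0.$$
So there are no morphisms of negative degree in $\cC=i_*\cA_S$, and
hence none in $\cB$. Moreover, every morphism in $\cC$ comes from
$\cA_S$.

We write $\cC_1*\cC_2$ for the class of objects $E$ that fit into a
triangle $E_1\to E\to E_2$ with $E_k\in\cC_k$. This operation is
associative. An object of $\cC*\cC[1]$ is the cone of a morphism in
$\cC$. Taking the kernel and the cokernel of this morphism in $\cA_S$,
we see that the object lies in $\cC[1]*\cC$. For $k\ge2$, a triangle
defining an object of $\cC*\cC[k]$ splits. Thus
$\cC*\cC[k]\subset\cC[k]*\cC$ for all $k\ge1$. Every object of $\cD$
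lies in some $\cC[k_1]*\dots*\cC[k_n]$, and we can now reorder the
factors so that $k_1\ge\dots\ge k_n$. This shows that $\cB$ is a heart
(see \cite[Lemma~3.2]{Bridgeland}). The functor $i_*$ maps $\cA_S$ to
$\cB$, so it is t-exact.

If $E\in\cB$ is killed by $s$, then \eqref{eq:tr1} gives
$E=\cH^0(i_*i^*E)=i_*\cH^0(i^*E)$, so $E\in\cC$. In particular, $\cC$
is closed under subobjects in $\cB$. Hence its objects are noetherian
in $\cB$, and so are their extensions.
\end{proof}

From now on we regard $\cA_S$ as a subcategory of $\cB$.

\begin{lmm}\label{lmm:perfect}
Let $E\in\cB$ be such that $\ker s=\im s$ in $E$. Then
$G=E/sE\in\cA_S$ is a perfect complex on $X\times S$.
\end{lmm}
\begin{proof}
Let $\pi:E\to i_*G$ be the projection. By \eqref{eq:tr1}, for any
$E'\in\cB$ the only cohomology objects of $i^*E'$ are
$\cH^{-1}=\ker s$ and $\cH^0=E'/sE'$. Therefore the morphism
$i^*\pi:i^*E\to i^*i_*G$ induces zero on $\cH^{-1}$ and an isomorphism
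on $\cH^0$. The first property means that the composition
$$\cH^{-1}(i^*E)[1]\to i^*E\to i^*i_*G$$
vanishes. So $i^*\pi$ factors through a morphism
$\cH^0(i^*E)\to i^*i_*G$, which induces an isomorphism on $\cH^0$. It
follows that $G=\cH^0(i^*i_*G)$ is a direct summand of $i^*i_*G$. The
last complex is perfect, because $i_*G$ is perfect.
\end{proof}

\subsection{Pieces of a sheaf}
Let $F$ be a coherent sheaf on $\fX\times\fS$ without $s$-torsion. The
sheaves $F/s^nF$ are iterated extensions of $F/sF$. So they lie in
$\cD$, and there is a finite set $J\subset\Z$ such that
$\cH^j(F/s^nF)=0$ for all $j\notin J$ and all $n$. Multiplication by $s$
gives maps $F/s^nF\to F/s^{n+1}F$, and we define
$$M^j=\varinjlim_n\cH^j(F/s^nF)\in\Ind\cB.$$
Recall that $\Ind\cB$ is a Grothendieck abelian category whose
noetherian objects are exactly the objects of $\cB$
\cite[Chapter~II]{Gabriel}. For $M\in\Ind\cB$, we denote the kernel of
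$s^n$ on $M$ by $M_{(n)}$. The object $M^j$ is the union of the
$M^j_{(n)}$.

Consider the exact sequences
$$0\to F/s^nF\xrightarrow{\ s^m\ }F/s^{n+m}F\to F/s^mF\to0.$$
Taking cohomology and passing to the limit over $m$, we get an exact
sequence
\begin{equation}\label{eq:les}
M^{j-1}\to\cH^j(F/s^nF)\to M^j\xrightarrow{\ s^n\ }M^j
\to\cH^{j+1}(F/s^nF).
\end{equation}
It shows that $M^j_{(n)}$ and $M^j/sM^j$ are noetherian. The images of
the $M^j_{(k)}$ in $M^j/sM^j$ form an exhaustive increasing chain, so
$M^j=M^j_{(k)}+sM^j$ for large $k$. Then $s^kM^j=s^{k+1}M^j$. Thus the
subobject
$$N^j=s^kM^j,\qquad k\gg0,$$
does not depend on $k$, and $s$ is surjective on it.

\begin{dfn}
The $j$-th \emph{piece} of $F$ is the object
$G^j(F)=N^j_{(1)}\in\cA_S$.
\end{dfn}

\begin{rmr}\label{rmr:functor}
The construction involves no choices. So $G^j$ is a $\C$-linear
functor, and it commutes with pullback by those automorphisms of $\fX$
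over $\C[[s]]$ whose restriction to $X$ preserves $\cA$. It also
commutes with isomorphisms between affine open subsets of $\fU$ over
$\C[[s]]$.
\end{rmr}

\begin{prp}\label{prp:pieces}
The pieces have the following properties.
\begin{enumerate}
\item $G^j(F)$ is a perfect complex on $X\times S$. It is zero for
$j\notin J$.
\item The formation of $G^j(F)$ commutes with restriction to affine
open subsets of $\fS$.
\item If $F/sF\ne0$, then $G^j(F)\ne0$ for some $j$.
\end{enumerate}
\end{prp}
\begin{proof}
Let $E=N^j_{(2)}\in\cB$. As $s$ is surjective on $N^j$, both the kernel
and the image of $s$ on $E$ are equal to $G^j(F)$. Hence
$E/sE\simeq G^j(F)$, and the first statement follows from
Lemma~\ref{lmm:perfect}.

Restriction to an affine open subset with special fibre $S'$ maps
$\cA_S$ to $\cA_{S'}$. So it is t-exact on $\cD$, and it extends to an
exact functor on $\Ind\cB$ that commutes with direct limits. This
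proves the second statement.

Assume that all the pieces vanish. Then $N^j_{(n)}=0$ for all $n$, so
$N^j=0$. Hence there is a $k$ such that $s^k$ kills all the $M^j$. By
\eqref{eq:les}, $s^{2k}$ kills $\cH^j(F/s^nF)$ for all $j$ and $n$. If
$s^a$ and $s^b$ kill the outer terms of a triangle, then $s^{a+b}$ kills
its middle term. Therefore $s^c$, where $c=2k\cdot\#J$, kills $F/s^nF$
for all $n$. For $n=c+1$ this gives $s^cF=s^{c+1}F$. As $F$ has no
$s$-torsion, we get $F=sF$.
\end{proof}

\section{Tate curves and numerically trivial objects}\label{tate}
\subsection{Tate curves}
Let $r\ge3$. The formal Tate curve $\fC$ with $r$ components (see
\cite[Chapter~VII]{DR}) is glued from the charts
$$\fV_k=\Spf\C[x_k,y_k]^\wedge,\qquad s=x_ky_k,\qquad k\in\Z/r.$$
The open subset $\{x_k\ne0\}\subset\fV_k$ is identified with
$\{y_{k+1}\ne0\}\subset\fV_{k+1}$ by $x_k=y_{k+1}^{-1}$. The special
fibre of $\fC$ is a cycle of $r$ projective lines. We let $\Gm$ act on
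$\fC$ so that $x_k$ has weight $1$ and $y_k$ has weight $-1$. By an
action on a formal scheme we mean a compatible system of actions on its
reductions modulo $s^n$, fixing $s$.

\begin{dfn}
Assume that $\Gm$ acts on $X$. We say that $X$ \emph{carries a Tate
curve} if the action extends to a formal deformation $\fX$ of $X$ that
admits an equivariant closed immersion $\fC\to\fX$ over $\C[[s]]$, for
some $r\ge3$.
\end{dfn}

Let $\fB=\Spf\C[z^{\pm1}][[s]]$. Its special fibre is
$B=\Spec\C[z^{\pm1}]$. We identify $\fB$ with the open subset
$\{u\ne0\}\subset\fU$ by $z=u$, and with the open subset
$\{v\ne0\}\subset\fU$ by $z=v^{-1}$. The group $\Gm$ acts trivially on
$\fB$ and $\fU$.

For any $w=(w_k)\in\Z^{\Z/r}$, we define an equivariant line bundle
$L_w$ on $\fC\times\fB$ as follows. On $\fV_k\times\fB$ it has a
generator $e_k$ of weight $w_k$, and
\begin{equation}\label{eq:glue}
e_k=\gamma_k\,x_k^{w_k-w_{k+1}}e_{k+1}
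\end{equation}
on the overlaps. Here the $\gamma_k$ are any units on $\fB$ with
$\prod_k\gamma_k=z$. Rescaling the generators, we see that $L_w$ does
not depend on the choice of the $\gamma_k$, up to an equivariant
isomorphism. Note that $L_{w+(1,\dots,1)}$ is the bundle $L_w$ with its
linearization multiplied by the character of weight $1$.

We denote the standard basis of $\Z^{\Z/r}$ by $(\delta_k)$.

\begin{lmm}\label{lmm:family}
For any $w$ and $k$, there is an equivariant coherent sheaf on
$\fC\times\fU$, without $s$-torsion, which restricts to $L_w$ over
$\{u\ne0\}$ and to $L_{w+\delta_k}$ over $\{v\ne0\}$.
\end{lmm}
\begin{proof}
The ring of functions on $\fV_k\times\fU$ is the completion of
$\C[x_k,y_k,u,v]/(x_ky_k-uv)$. On this chart we take the ideal generated
by $e=u$ and $e'=x_k$. It has no $s$-torsion. We linearize it so that
$e$ has weight $w_k$ and $e'$ has weight $w_k+1$. We have
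$$x_ke=ue',\qquad y_ke'=ve.$$
So the ideal is freely generated by $e'$ where $x_k\ne0$ or $v\ne0$,
and by $e$ where $y_k\ne0$ or $u\ne0$. On $\fV_l\times\fU$, for
$l\ne k$, we take a free module with a generator $e_l$ of weight $w_l$.
We glue these modules by
$$e_{k-1}=x_{k-1}^{w_{k-1}-w_k}e,\qquad
e'=x_k^{w_k+1-w_{k+1}}e_{k+1},$$
and by $e_l=x_l^{w_l-w_{l+1}}e_{l+1}$ on the other overlaps.

Over $\{u\ne0\}$ we use the generator $e$. It satisfies
$e=u\,x_k^{w_k-w_{k+1}}e_{k+1}$, which is \eqref{eq:glue} for $w$ with
$\gamma_k=u$. Over $\{v\ne0\}$ we use the generator $e'$. As
$y_k=x_{k-1}^{-1}$, we have
$e_{k-1}=v^{-1}x_{k-1}^{w_{k-1}-w_k-1}e'$, which is \eqref{eq:glue} for
$w+\delta_k$ with $\gamma_{k-1}=v^{-1}$.
\end{proof}

\subsection{The obstruction}
\begin{thr}\label{thr:obstruction}
Let $X$ be a smooth complete variety with an action of $\Gm$, and assume
that $X$ carries a Tate curve. Then every noetherian heart
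$\cA\subset D(X)$ contains a nonzero object $A$ such that
$\chi(X,A\otimes V)=0$ for all $\Gm$-equivariant vector bundles $V$ on
$X$.
\end{thr}
\begin{proof}
Let $F_w$ be the direct image of $L_w$ on $\fX\times\fB$. We claim that
some piece of $F_0$ is not supported over a finite subset of $B$.
Otherwise all the pieces would vanish over some nonempty open subset of
$B$. This contradicts Proposition~\ref{prp:pieces}, because the support
of $F_0/sF_0$ maps onto $B$. We fix the index $j$ of such a piece. By
Lemma~\ref{lmm:fibre}, there is a point $t\in B$ such that
$$A=G^j(F_0)_t$$
is a nonzero object of $\cA$. Let $V$ be an equivariant vector bundle.
We will show that $\chi(X,A\otimes V)$ is divisible by every prime
$\ell$.

Let $\fS\subset\fU$ be a connected affine open subset, and let $F$ be an
equivariant coherent sheaf on $\fX\times\fS$ without $s$-torsion. By
Lemma~\ref{lmm:inv} and Remark~\ref{rmr:functor}, the linearization of
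$F$ gives isomorphisms $g^*G^j(F)\simeq G^j(F)$, for
$g\in\mu_\ell\subset\Gm$, which satisfy the cocycle condition in
$D(X\times S)$. So the group $\mu_\ell$ acts on the object
$$P(F)=q_*(G^j(F)\otimes p^*V)\in D(S),$$
where $p$ and $q$ are the projections of $X\times S$ to $X$ and $S$.
The complex $P(F)$ is perfect, since $G^j(F)$ is perfect and $q$ is flat
and proper. Idempotents split in the category of perfect complexes, so
we get a weight decomposition
$$P(F)=\bigoplus_{a\in\Z/\ell}P_a(F).$$
The Euler characteristic of the derived fibre of a perfect complex is a
locally constant function on $S$. We denote its value for $P_a(F)$ by
$d_a(F)\in\Z$. By Proposition~\ref{prp:pieces}, this number does not
change if we restrict $F$ to a nonempty connected affine open subset of
$\fS$.

The formal scheme $\fU$ is connected. Taking for $F$ the direct image
of the sheaf from Lemma~\ref{lmm:family}, we obtain
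$$d_a(F_w)=d_a(F_{w+\delta_k})$$
for all $w$ and $k$. Therefore
$$d_a(F_0)=d_a(F_{(1,\dots,1)})=d_{a-1}(F_0),$$
where the second equality holds because $F_{(1,\dots,1)}$ is $F_0$
twisted by the character of weight $1$. So the $\ell$ numbers
$d_a(F_0)$ are equal. By base change, their sum is
$\chi(X,A\otimes V)$.
\end{proof}

\begin{rmr}
The sheaves of Lemma~\ref{lmm:family} can be reduced modulo $s$, and so
they make sense on any invariant cycle of curves in $X$ with the right
weights. But then there is no reason for their cohomology objects to be
perfect over the node of $\Spec\C[u,v]/(uv)$, and the numbers $d_a$ on
the two branches may differ. The deformation of $X$ is used precisely
to get Lemma~\ref{lmm:perfect}.
\end{rmr}

\section{Construction of the toric threefold}\label{toric}
\subsection{The fan}\label{fan}
Let $\zeta$ be the root of unity $e^{\pi\sqrt{-1}/3}$, so that
$1+\zeta^2=\zeta$. In the lattice $N=\Z[\zeta]\oplus\Z$ we consider the
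vectors $\pm\lambda$, where $\lambda=(0,1)$, and
$$a_k=(\zeta^k,1),\qquad b_k=(\zeta^k,-1),\qquad k\in\Z/6.$$
Let $\Sigma$ consist of the $24$ cones
$$\cone{\lambda,a_k,a_{k+1}},\quad\cone{-\lambda,b_k,b_{k+1}},\quad
\sigma_k=\cone{a_k,b_{k+1},b_{k+2}},\quad
\tau_k=\cone{a_k,a_{k+1},b_{k+2}}$$
and their faces. As an abstract simplicial complex, $\Sigma$ is a
sphere. The triangles $\sigma_k$, $\tau_k$ form an annulus, and its two
boundary hexagons are coned off by $\lambda$ and $-\lambda$. This
collection is preserved by the rotation $(z,h)\mapsto(\zeta z,h)$ and by
the involution $(z,h)\mapsto(\bar z,-h)$, which exchanges $a_k$ with
$b_{-k}$.

\begin{lmm}
$\Sigma$ is a smooth complete fan.
\end{lmm}
\begin{proof}
We have
\begin{equation}\label{eq:lambda}
\lambda=a_0-b_1+b_2,\qquad \lambda=-a_0+a_1-b_2.
\end{equation}
As $1,\zeta$ is a basis of $\Z[\zeta]$, the generators of each of the
cones $\sigma_0$, $\tau_0$ and $\cone{\lambda,a_0,a_1}$ form a basis of
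$N$. Up to symmetry there are four walls, namely $\cone{\lambda,a_0}$,
$\cone{a_0,a_1}$, $\cone{a_0,b_1}$ and $\cone{a_0,b_2}$. The generators
of the two cones adjacent to these walls satisfy, respectively,
\begin{equation}\label{eq:walls}
\begin{aligned}
a_{-1}+a_1&=\lambda+a_0,&\qquad \lambda+b_2&=a_1-a_0,\\
a_{-1}+b_2&=0,&\qquad a_1+b_1&=2a_0+2b_2.
\end{aligned}
\end{equation}
So adjacent cones lie on opposite sides of their common wall. Hence the
natural map from the abstract sphere to the unit sphere of $N_\R$ is a
branched covering. The six cones having $\lambda$ as a generator go once
around it. No other maximal cone contains $\lambda$: for $\sigma_k$ and
$\tau_k$ this follows from \eqref{eq:lambda}, and the remaining cones
lie in the lower half-space. So the covering has degree one.
\end{proof}

Let $Y$ be the toric threefold defined by $\Sigma$. We let $\Gm$ act on
$Y$ through the one-parameter subgroup $-\lambda$. For a ray generator
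$\rho$, we denote the corresponding divisor by $D_\rho$. Let
$\Gamma\subset Y$ be the union of the twelve invariant curves given by
the walls
$$\dots,\ \cone{a_{-1},b_1},\ \cone{a_0,b_1},\ \cone{a_0,b_2},\
\cone{a_1,b_2},\ \cone{a_1,b_3},\ \dots$$
It is a cycle of projective lines. Its nodes are the fixed points given
by the cones $\sigma_k$ and $\tau_k$. In the affine chart of a node,
$\Gamma$ is a union of two coordinate axes. By \eqref{eq:lambda}, the
coordinate on the later of the two curves has weight $1$, and the
coordinate on the earlier one has weight $-1$. Thus $\Gamma$ is
equivariantly isomorphic to the special fibre of the Tate curve $\fC$
with $r=12$.

\subsection{Smoothing the cycle}
Let $I\subset\cO_Y$ be the ideal sheaf of $\Gamma$ and let $T_Y$ be the
tangent bundle. The sheaves $\cO(D_\rho)$ are linearized as subsheaves
of the sheaf of rational functions.

We will use the following description of their cohomology
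\cite[Theorem~9.1.3]{CLS}. For $m\in\Hom(N,\Z)$, let $\Sigma_{\rho,m}$ be
the full subcomplex of $\Sigma$ on the vertices $\rho'\ne\rho$ with
$m(\rho')<0$, together with $\rho$ if $m(\rho)<-1$. Then the part of
$H^j(Y,\cO(D_\rho))$ of degree $m$ is
$\tilde H^{j-1}(\Sigma_{\rho,m},\C)$. The same description holds for
torus-invariant open subsets of $Y$, and it is compatible with
restriction. The $\Gm$-invariant part is the sum over all $m$ with
$m(\lambda)=0$.

\begin{lmm}\label{lmm:band}
If $\rho=a_k$ or $\rho=b_k$, then $H^2(Y,I(D_\rho))^{\Gm}=0$.
\end{lmm}
\begin{proof}
The symmetries of $\Sigma$ preserve $\Gamma$ and the subgroup $\Gm$. So
we may assume that $\rho=a_0$. We put $L=\cO(D_\rho)$. It is enough to
show that $H^2(Y,L)^\Gm=0$ and that the map
$H^1(Y,L)^\Gm\to H^1(\Gamma,L)$ is surjective.

Let $m(\lambda)=0$. Then $m(a_k)=m(b_k)$, and this number is negative
for at most three consecutive values of $k$. Up to rotation,
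$\Sigma_{\rho,m}$ is therefore a full subcomplex of the complex spanned
by $a_0,a_1,a_2,b_0,b_1,b_2$. The latter consists of the triangles
$\sigma_0$ and $\tau_0$, which share an edge, and of the two pendant
edges $\cone{a_1,a_2}$ and $\cone{b_0,b_1}$. All its full subcomplexes
have zero first cohomology. Hence $H^2(Y,L)^\Gm=0$.

Let $C\subset\Gamma$ be the curve given by $\cone{a_0,b_2}$. By
\eqref{eq:walls}, the degrees of $L$ on the consecutive curves
$$\cone{a_{-1},b_1},\quad\cone{a_0,b_1},\quad\cone{a_0,b_2},\quad
\cone{a_1,b_2}$$
are $1,0,-2,1$, and its degrees on the other components of $\Gamma$ are
zero. The kernel of $L|_\Gamma\to L|_C$ is thus a line bundle of
multidegree $(-1,1,0,\dots,0)$ on a chain of eleven lines. It has no
first cohomology. Therefore
$$H^1(\Gamma,L)\simeq H^1(C,L)=H^1(\PP^1,\cO(-2))=\C.$$

Let $U\subset Y$ be the union of the charts of $\sigma_0$ and $\tau_0$.
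It is the total space of $\cO(-2)^{\oplus2}$ over $C$, and $L|_U$ is the
pullback of $\cO(-2)$. Hence
$$H^1(U,L)=\bigoplus_{n\ge0}H^1(\PP^1,\cO(2n-2))^{\oplus(n+1)}$$
maps isomorphically onto $H^1(C,L)$. Now define $m$ by
$m(\lambda)=0$ and $m(a_0)=m(a_1)=-1$. The complex $\Sigma_{\rho,m}$ is
the disjoint union of the vertex $a_1$ and the edge $\cone{b_0,b_1}$.
The corresponding complex for $U$ consists of the two vertices $a_1$ and
$b_1$. So the restriction map $H^1(Y,L)\to H^1(U,L)$ is nonzero in
degree $m$. This proves the surjectivity.
\end{proof}

\begin{crl}\label{crl:vanish}
We have $H^2(Y,I\otimes T_Y)^\Gm=0$.
\end{crl}
\begin{proof}
Let $W=\{(c_\rho)\in\C^{14}\mid\sum c_\rho\rho=0\}$. The Euler sequence
\cite[Theorem~8.1.6]{CLS}, tensored with $I$, is an equivariant exact
sequence
$$0\to W\otimes I\to\bigoplus_\rho I(D_\rho)\to I\otimes T_Y\to0,$$
where the first map is $(c_\rho)\otimes f\mapsto(c_\rho f)$. We have
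$H^3(Y,I)=H^3(Y,\cO_Y)=0$. In view of Lemma~\ref{lmm:band}, it remains
to show that the map
$$W\otimes H^2(Y,I)^\Gm\to
H^2(Y,I(D_\lambda))^\Gm\oplus H^2(Y,I(D_{-\lambda}))^\Gm$$
is surjective. Let $D=D_{\pm\lambda}$. This divisor does not meet
$\Gamma$, so $I(D)/I=\cO_D(D)$. The group $\Gm$ fixes $D$ pointwise and
acts on $\cO_D(D)$ with a nonzero weight. Hence
$H^2(Y,I)^\Gm\to H^2(Y,I(D))^\Gm$ is surjective. Finally, the projection
$W\to\C^2$, $(c_\rho)\mapsto(c_\lambda,c_{-\lambda})$, is surjective,
since the vectors $a_k$ span $N\otimes\C$.
\end{proof}

\begin{prp}\label{prp:carries}
The threefold $Y$ carries a Tate curve.
\end{prp}
\begin{proof}
Let $R_n=\C[s]/(s^n)$ and let $C_n$ be the reduction of $\fC$ modulo
$s^n$. We will construct compatible smooth $R_n$-schemes $Y_n$ with an
action of $\Gm$, and equivariant $R_n$-morphisms $f_n:C_n\to Y_n$,
starting from the inclusion $f_1:\Gamma\to Y$. The morphisms $f_n$ are
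then automatically closed immersions.

Assume that $(Y_n,f_n)$ is given. Let $U\subset Y$ be a torus-invariant
affine open subset. By a lifting over $U$ we mean a smooth
$R_{n+1}$-scheme $U'$ with an action of $\Gm$, extending $Y_n|_U$,
together with an equivariant morphism $C_{n+1}|_U\to U'$ extending
$f_n$.

A lifting exists over every chart $U\simeq\mathbb A^3$. Indeed, we lift
the coordinates to homogeneous functions on $Y_n|_U$, which identifies
it with $\mathbb A^3_{R_n}$. Then we lift their pullbacks under $f_n$ to
homogeneous functions on the affine scheme $C_{n+1}|_U$.

Any two liftings over the same $U$ are isomorphic. Indeed, $U$ is
smooth and affine and $\Gm$ is linearly reductive, so the two schemes
are equivariantly isomorphic as extensions of $Y_n|_U$. The two
morphisms from $C_{n+1}|_U$ then differ by an invariant section of
$T_Y|_\Gamma$ over $U$. This section extends to an invariant vector
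field on $U$, by which we correct the isomorphism. The same description
shows that the automorphism group of a lifting is
$H^0(U,I\otimes T_Y)^\Gm$.

We choose liftings over the charts and isomorphisms between them over
the double intersections. The failure of the cocycle condition on the
triple intersections is a \v Cech cocycle, which defines a class in
$H^2(Y,I\otimes T_Y)^\Gm$. This group is zero by
Corollary~\ref{crl:vanish}. So the isomorphisms can be modified in such
a way that the liftings glue to a pair $(Y_{n+1},f_{n+1})$.
\end{proof}

\subsection{Non-existence of stability conditions}
\begin{thr}\label{main}
Let $n\ge0$ and let $X$ be the smooth complete toric variety
$Y\times\PP^n$. Then every noetherian heart in $D(X)$ contains a nonzero
object whose class in $K(X)\otimes\Q$ is zero. The category $D(X)$ has
no stability conditions.
\end{thr}
\begin{proof}
We let $\Gm$ act trivially on $\PP^n$. Multiplying the deformation from
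Proposition~\ref{prp:carries} by $\PP^n$, we see that $X$ carries a Tate
curve. Every line bundle on a toric variety has a linearization. So, by
Theorem~\ref{thr:obstruction}, any noetherian heart contains a nonzero
object $A$ with $\chi(X,A\otimes L)=0$ for all line bundles $L$.

The rational Chow ring of a smooth complete toric variety is isomorphic
to its rational cohomology ring and is generated by divisors
\cite[Theorem~10.8]{Danilov}. Hence the Chern character identifies
$K(X)\otimes\Q$ with $H^*(X,\Q)$, and this space is spanned by the
classes of line bundles. By the Riemann--Roch theorem and Poincar\'e
duality, the pairing $\chi(X,-\otimes-)$ on it is non-degenerate.
Therefore the class of $A$ is zero.

If $D(X)$ had a stability condition, then by Lemma~\ref{lmm:noeth} it
would have a stability condition $(\cA,Z)$ with $\cA$ noetherian. For
the nonzero object $A\in\cA$ found above we would have $Z(A)=0$, which
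is impossible.
\end{proof}

In particular, the existence of stability conditions is not a
birational invariant of smooth complete varieties. More precisely, it
can be lost under a single smooth blow-down.

\begin{crl}
There is a smooth complete toric threefold that has no stability
conditions, while its blow-up along an invariant curve has one.
\end{crl}
\begin{proof}
By the toric Chow lemma \cite[Theorem~6.1.18]{CLS}, there is a toric
birational morphism $Y'\to Y$ with $Y'$ projective. By a theorem of
De Concini and Procesi \cite{DP}, there is a sequence of blow-ups of
invariant curves $\tilde Y\to\dots\to Y$ such that $\tilde Y$ dominates
$Y'$. The variety $\tilde Y$ is projective over $Y$, hence over $Y'$,
and so it is projective. It has a stability condition by \cite{Li}. As
$Y$ has none, one of the blow-ups in the sequence has the required
property.
\end{proof}

\begin{rmr}
The support property was used only in Lemma~\ref{lmm:noeth}. Without
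it, Theorem~\ref{main} still excludes all pairs $(\cA,Z)$ that satisfy
the first two conditions of Definition~\ref{dfn:stab} and have a
noetherian heart, for example those with $Z(\Lambda)\subset\Q+i\Q$. We
make no claim about pairs that have neither the support property nor a
noetherian heart.
\end{rmr}

\begin{thebibliography}{99}

\bibitem{AP}
Dan Abramovich and Alexander Polishchuk, \emph{Sheaves of t-structures
and valuative criteria for stable complexes}, J. Reine Angew. Math.
\textbf{590} (2006), 89--130.

\bibitem{AB}
Daniele Arcara and Aaron Bertram, \emph{Bridgeland-stable moduli spaces
for $K$-trivial surfaces}, J. Eur. Math. Soc. \textbf{15} (2013), 1--38.

\bibitem{Bayer}
Arend Bayer, \emph{A short proof of the deformation property of
Bridgeland stability conditions}, Math. Ann. \textbf{375} (2019),
1597--1613.

\bibitem{BLMNPS}
Arend Bayer, Mart\'\i\ Lahoz, Emanuele Macr\`\i, Howard Nuer, Alexander
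Perry, and Paolo Stellari, \emph{Stability conditions in families},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{133} (2021), 157--325.

\bibitem{BMT}
Arend Bayer, Emanuele Macr\`\i, and Yukinobu Toda, \emph{Bridgeland
stability conditions on threefolds I: Bogomolov--Gieseker type
inequalities}, J. Algebraic Geom. \textbf{23} (2014), 117--163.

\bibitem{BBD}
Alexander Beilinson, Joseph Bernstein, and Pierre Deligne,
\emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BO}
Alexei Bondal and Dmitri Orlov, \emph{Semiorthogonal decomposition for
algebraic varieties}, arXiv:alg-geom/9506012.

\bibitem{BvdB}
Alexei Bondal and Michel Van den Bergh, \emph{Generators and
representability of functors in commutative and noncommutative
geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.

\bibitem{Bridgeland}
Tom Bridgeland, \emph{Stability conditions on triangulated categories},
Ann. of Math. (2) \textbf{166} (2007), 317--345.

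\bibitem{BridgelandK3}
Tom Bridgeland, \emph{Stability conditions on $K3$ surfaces}, Duke
Math. J. \textbf{141} (2008), 241--291.

\bibitem{Campana}
Fr\'ed\'eric Campana, \emph{The class $\mathcal C$ is not stable by
small deformations}, Math. Ann. \textbf{290} (1991), 19--30.

\bibitem{CLS}
David Cox, John Little, and Henry Schenck, \emph{Toric varieties},
Graduate Studies in Mathematics, vol.~124, American Mathematical
Society, 2011.

\bibitem{Danilov}
Vladimir Danilov, \emph{The geometry of toric varieties}, Russian Math.
Surveys \textbf{33} (1978), no.~2, 97--154.

\bibitem{DP}
Corrado De Concini and Claudio Procesi, \emph{Complete symmetric
varieties II. Intersection theory}, Algebraic groups and related
topics, Adv. Stud. Pure Math., vol.~6, 1985, pp.~481--513.

\bibitem{DR}
Pierre Deligne and Michael Rapoport, \emph{Les sch\'emas de modules de
courbes elliptiques}, Modular functions of one variable II, Lecture
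Notes in Math., vol.~349, Springer, 1973, pp.~143--316.

\bibitem{Gabriel}
Pierre Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math.
France \textbf{90} (1962), 323--448.

\bibitem{Ilten}
Nathan Ilten, \emph{Deformations of smooth toric surfaces}, Manuscripta
Math. \textbf{134} (2011), 123--137.

\bibitem{IT}
Nathan Ilten and Charles Turo, \emph{Deformations of smooth complete
toric varieties: obstructions and the cup product}, Algebra Number
Theory \textbf{14} (2020), 907--926.

\bibitem{KS}
Maxim Kontsevich and Yan Soibelman, \emph{Stability structures, motivic
Donaldson--Thomas invariants and cluster transformations},
arXiv:0811.2435.

\bibitem{Langton}
Stacy Langton, \emph{Valuative criteria for families of vector bundles
on algebraic varieties}, Ann. of Math. (2) \textbf{101} (1975), 88--110.

\bibitem{LP}
Claude LeBrun and Yat Sun Poon, \emph{Twistors, K\"ahler manifolds, and
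bimeromorphic geometry II}, J. Amer. Math. Soc. \textbf{5} (1992),
317--325.

\bibitem{Li}
Chunyi Li, \emph{Existence of stability conditions on every projective
manifold}, preprint, 2026.

\bibitem{Polishchuk}
Alexander Polishchuk, \emph{Constant families of t-structures on derived
categories of coherent sheaves}, Mosc. Math. J. \textbf{7} (2007),
109--134.

\end{thebibliography}
\end{document}
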